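\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{propalph}{Proposition}
\renewcommand{\thepropalph}{\Alph{propalph}}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}{Claim}
\newtheorem{question}{Question}

\newcommand{\trunc}[2]{\left\lfloor #1 \right\rfloor_{#2}}
\newcommand{\diam}{\mathrm{diam}}

\begin{document}

\title[Knaster's problem on dendroids]{Knaster's problem\\on retractions of dendroids onto trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every dendroid $X$ and every $\varepsilon > 0$, there is a retraction of $X$ onto a tree which moves each point less than $\varepsilon$.  This settles a problem which goes back to Knaster.  The tree can be chosen to contain any given tree in $X$, and the retraction can be chosen to map each of finitely many given subcontinua into itself.  The proof truncates $X$ to a compact graph, and shows that this graph folds continuously onto a finite part of itself.  It follows that products, cones and hyperspaces of dendroids have the fixed-point property.
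\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A \emph{dendroid} is an arcwise connected continuum in which the intersection of any two subcontinua is connected.  Borsuk \cite{borsuk1954} proved in 1954 that these continua have the fixed-point property, and their systematic study began a few years later in Knaster's seminar in Wroc{\l}aw.  Examples include trees, dendrites, the comb, and the cone over the Cantor set.

Any two points of a dendroid $X$ are joined by a unique arc, so any finite subset of $X$ spans a tree.  Hence $X$ contains trees which are as dense in it as we please.  If $X$ is locally connected, then sending each point to the first point at which an arc from it meets such a tree gives a retraction which moves points very little.  In general this function is not continuous, since nearby points may be joined to the tree along quite different arcs.  Cook \cite{cook1970} proved in 1970 that every dendroid does have maps with arbitrarily small fibers onto trees.  His trees, however, are abstract ones, and need not be realized inside $X$.

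Call a retraction $\rho$ of $X$ onto a subset an \emph{$\varepsilon$-retraction} if $d(x,\rho(x)) < \varepsilon$ for all $x \in X$.  The following question is attributed to Knaster, and is one of the oldest and best known questions about dendroids (see the survey \cite{martinez2007}): does every dendroid admit, for every $\varepsilon > 0$, an $\varepsilon$-retraction onto a tree?  We show that it does, in the following relative form.

\begin{thm}[Main Theorem]
\label{thm:main}
Let $X$ be a dendroid, let $T_0 \subseteq X$ be a tree, let $Y_1,\ldots,Y_k$ be subcontinua of $X$, and let $\varepsilon > 0$.  Then there exist a tree $T$ with $T_0 \subseteq T \subseteq X$ and an $\varepsilon$-retraction $\rho \colon X \to T$ such that $\rho(Y_j) \subseteq Y_j$ for each $j$.
\end{thm}

A continuum with arbitrarily small retractions onto trees is tree-like, and so any two of its subcontinua have connected intersection.  Thus Theorem~\ref{thm:main} characterizes dendroids among arcwise connected continua.

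Much of the interest in Knaster's problem comes from fixed point theory.  The fixed-point property is not in general inherited by products, cones or hyperspaces, but small retractions pass to all of these.  We deduce that products, cones and hyperspaces of dendroids have the fixed-point property (Corollary~\ref{cor:fpp}).  We also deduce that every dendroid is the inverse limit of an increasing sequence of its own subtrees, with retractions as bonding maps, in a way which is compatible with any countable family of subcontinua (Corollary~\ref{cor:inverse limit}).

\subsection{Earlier work}
\label{sec:prev work}

In 1971, Fugate answered Knaster's question affirmatively for \emph{fans} \cite{fugate1971fans}, which are the dendroids with one ramification point, and for \emph{smooth} dendroids \cite{fugate1971smooth}, which are those containing a point $o$ such that the arc from $o$ to $x$ depends continuously on $x$.  The use of small retractions to obtain fixed point theorems goes back to those papers.  In a preprint from 2007, Cauty \cite{cauty2007} announced an affirmative answer in general, along with consequences for inverse limits and fixed points.  To the best of our knowledge that preprint has not been published, and the problem is still regarded as open.  We have not had access to it, and nothing below depends on it.  We are not aware of an earlier statement involving the subcontinua $Y_j$.

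Our method bears some resemblance to the solution of the Nadler-Quinn problem by Ammerlaan, Anu\v{s}i\'{c} and Hoehn \cite{aah2024}.  Those authors have to control an infinite family of interval maps of unbounded complexity.  They first \emph{truncate} each map with respect to a finite set of levels, erasing every excursion which does not reach a new level.  The truncated maps have only finitely many contour factors, so by the pigeonhole principle one finite pattern serves for infinitely many of the maps.  An approximation theorem then carries the conclusion back to the continuum.

We have to control the family of all arcs in a dendroid.  We truncate with respect to a finite closed cover, erasing all motion which takes place within one member of the cover.  Each arc then becomes a finite path in a graph.  These paths can be arbitrarily long, so our finiteness argument has to be carried out locally: the Baire Category Theorem bounds their length on an open set, and compactness then provides finitely many patterns for their initial parts (Lemma~\ref{lem:reduction}).  This only reduces the problem to smaller sets.  We complete the argument by an induction along the branches of the graph (Theorem~\ref{thm:folding}), which has no counterpart in \cite{aah2024}.

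Some further ingredients are familiar from elsewhere.  Continua are encoded by compact zero-dimensional graphs in projective Fra\"{i}ss\'{e} theory \cite{irwin-solecki2006}.  Building a homomorphism on a finite tree from the leaves toward the root, and iterating an endomorphism to obtain a retraction, are standard in graph theory \cite{hell-nesetril2004}.

\subsection{Overview of paper}
\label{sec:overview}

Section~\ref{sec:prelim} fixes notation and states the two theorems about dendroids which we quote.  These are labelled by letters.  In Section~\ref{sec:trunc} we define the truncation of a dendroid and establish its basic properties.  In Section~\ref{sec:foldings} we take these properties as axioms and introduce foldings.  Section~\ref{sec:stable} contains the heart of the argument, which is the existence of a locally constant folding.  Section~\ref{sec:approx} shows how to correct a suitable map into a tree so that it becomes a retraction.  We prove Theorem~\ref{thm:main} in Section~\ref{sec:main proof}, and give the corollaries and a question in Section~\ref{sec:discussion}.

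\subsection{Preliminaries}
\label{sec:prelim}

All \emph{maps} are continuous, and a \emph{continuum} is a non-empty compact connected metric space.  The word \emph{tree} is reserved for a continuum which is homeomorphic to a finite polyhedron of dimension at most one and contains no simple closed curve.  Trees are absolute retracts.

Let $X$ be a dendroid.  The following facts are elementary (see \cite{nadler1992} for background).  Any $x,y \in X$ are joined by a unique arc $[x,y]$, where $[x,x] = \{x\}$, and every subcontinuum which contains $x$ and $y$ contains $[x,y]$.  The smallest subcontinuum containing a given non-empty finite set is a tree.  If $A \subseteq X$ is a continuum and $x \in X$, there is a unique point $z \in A$ which lies on $[x,a]$ for every $a \in A$.  We call $z$ the \emph{first point} of $A$ from $x$.

Put $D(x,y) = \diam\,[x,y]$.  Since $[x,z] \subseteq [x,y] \cup [y,z]$, the function $D$ satisfies the triangle inequality, and clearly $d \leq D$.  It need not be continuous on $X \times X$, but it is continuous on $T \times T$ for each tree $T \subseteq X$.

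\begin{propalph}[Borsuk \cite{borsuk1954}]
\label{prop:borsuk}
In a dendroid, the union of an increasing sequence of arcs is contained in an arc.
\end{propalph}

\begin{propalph}[Cook \cite{cook1970}]
\label{prop:cook}
Every dendroid $X$ is tree-like.  That is, for each $\delta > 0$ there is a map from $X$ to a tree whose fibers have diameters less than $\delta$.  In particular, $\dim X \leq 1$.
\end{propalph}

A \emph{graph} is a set of vertices, possibly uncountable, with a symmetric irreflexive relation called adjacency.  A graph is \emph{connected} if any two vertices are joined by a finite path, and \emph{acyclic} if it has no cycles.  A \emph{ray} is an infinite sequence of distinct vertices in which consecutive terms are adjacent.  In a connected acyclic graph, any two vertices are joined by a unique path, and a non-empty set of vertices is \emph{convex} if it contains the path between any two of its members.  Every set of vertices is partitioned into maximal convex subsets, its \emph{convex components}.

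\section{Truncations of dendroids}
\label{sec:trunc}

In this section we replace a dendroid by a graph which records only its large-scale motion.  Throughout, $X$ is a dendroid and $\mathcal{F} = \langle F_1,\ldots,F_m \rangle$ is a sequence of closed subsets of $X$ such that the interiors of the sets $F_i$ cover $X$, and no point belongs to three of the sets $F_i$.  We call such a cover \emph{admissible}.  Since $\dim X \leq 1$, there are admissible covers by sets of arbitrarily small diameter.

\begin{defn}
\label{defn:trunc}
Let $V_i$ be the space of components of $F_i$, with the quotient topology.  The \emph{truncation} of $X$ with respect to $\mathcal{F}$ is the disjoint union
\[ V = \trunc{X}{\mathcal{F}} = V_1 \sqcup \cdots \sqcup V_m .\]
For $v \in V$, let $|v| \subseteq X$ denote the corresponding continuum, and for $P \subseteq V$ let $|P| = \bigcup_{v \in P} |v|$.  Distinct vertices $v,w \in V$ are \emph{adjacent} if $|v| \cap |w| \neq \emptyset$.
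\end{defn}

Note the following:
\begin{itemize}
\item $V$ is compact, metrizable and zero-dimensional, and $|P|$ is closed whenever $P$ is closed;
\item no two vertices of the same $V_i$ are adjacent, and no point of $X$ lies in three of the sets $|v|$; and
\item adjacency is a closed subset of $V \times V$, being the union over $i \neq j$ of the images of the compact sets $F_i \cap F_j$ in $V_i \times V_j$.
\end{itemize}

\begin{lem}
\label{lem:acyclic}
Consider an indexed family of subcontinua of a dendroid, no three of which have a common point.  Call two distinct indices adjacent if the corresponding continua meet.  Then the resulting graph is acyclic.
\end{lem}

\begin{proof}
Otherwise, let $A_1,\ldots,A_n$, $n \geq 3$, be the continua along a shortest cycle.  This cycle has no chords, so $A_1$ meets the continuum $A_2 \cup \cdots \cup A_n$ in $(A_1 \cap A_2) \cup (A_1 \cap A_n)$.  This is a union of two disjoint non-empty closed sets, which is impossible in a dendroid.
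\end{proof}

\begin{lem}
\label{lem:rayless}
Every tree in $X$ is covered by finitely many of the sets $|v|$.  The graph $V$ is connected and acyclic, and contains no ray.
\end{lem}

\begin{proof}
Since the interiors of the sets $F_i$ cover $X$, any arc can be cut into finitely many consecutive subarcs, each of which lies in some $F_i$, hence in some $|v|$.  This proves the first statement.  Applied to an arc from a point of $|v|$ to a point of $|w|$, it also shows that $v$ and $w$ are joined by a path.  By Lemma~\ref{lem:acyclic}, $V$ is acyclic.

Suppose that $v_0,v_1,\ldots$ is a ray, and let $A_n = |v_n|$.  Since $V$ is acyclic, $A_i \cap A_j = \emptyset$ whenever $|i-j| \geq 2$.  Fix $x \in A_0$, and let $z_n$ be the first point of $A_n$ from $x$.  The continuum $A_0 \cup \cdots \cup A_n$ contains $x$ and meets $A_{n+1}$, so it contains $z_{n+1}$.  Hence $z_{n+1} \in A_n$, and therefore $z_n \in [x,z_{n+1}]$.  Thus the arcs $[x,z_n]$ increase with $n$, and by Proposition~\ref{prop:borsuk} all of the points $z_n$ lie on one arc.  By the first statement, some set $|v|$ contains $z_n$ for infinitely many $n$.  Then $v$ is equal or adjacent to both $v_i$ and $v_j$ for some $j \geq i+3$.  This is impossible, because the unique path from $v_i$ to $v_j$ has length $j-i$.
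\end{proof}

The next Lemma approximates $V$ by finite acyclic graphs.  We refer to the members of a partition of $V$ as \emph{cells}, and call two distinct cells \emph{adjacent} if they contain adjacent vertices.

\begin{lem}
\label{lem:cells}
Every finite clopen partition $\mathcal{P}$ of $V$ is refined by a finite clopen partition $\Theta$ such that no cell of $\Theta$ contains two adjacent vertices, and the graph $\Theta$ is connected and acyclic.
\end{lem}

\begin{proof}
We may assume that each $P \in \mathcal{P}$ lies in one of the sets $V_i$.  Then no cell of $\mathcal{P}$ contains adjacent vertices, and no three of the closed sets $|P|$ have a common point.  By Proposition~\ref{prop:cook} and compactness, there is a map $g$ from $X$ to a tree $G$ whose fibers are so small that no three of the sets $g(|P|)$ have a common point.  Enlarge each $g(|P|)$ to a closed set $P^* \subseteq G$ with finitely many components, so slightly that still no three of the sets $P^*$ have a common point.

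For $P \in \mathcal{P}$ and a component $J$ of $P^*$, let
\[ c(P,J) = \{v \in P: g(|v|) \subseteq J\} .\]
The sets $g(|v|)$ are connected, so the non-empty sets $c(P,J)$ form a finite partition $\Theta$ which refines $\mathcal{P}$.  If $P \subseteq V_i$, then $c(P,J)$ is the image of the compact set $|P| \cap g^{-1}(J)$ under the quotient map $F_i \to V_i$.  So the cells are closed, and hence clopen.

If $c(P,J)$ and $c(P',J')$ are adjacent, then $J \cap J' \neq \emptyset$.  By Lemma~\ref{lem:acyclic}, applied in $G$ to the continua $J$ indexed by the pairs $(P,J)$, the graph $\Theta$ is acyclic.  It is connected because $V$ is.
\end{proof}

\section{Combinatorial dendroids and foldings}
\label{sec:foldings}

In this section and the next we work only with the graph $V$.  The following Definition lists the properties which we need.

\begin{defn}
\label{defn:comb}
A \emph{combinatorial dendroid} is a compact metric space $V$ which is also a graph, such that:
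\begin{enumerate}[label=(\arabic{*})]
\item adjacency is a closed subset of $V \times V$;
\item the graph $V$ is connected and acyclic, and contains no ray; and
\item there are finite clopen partitions $\Theta_1,\Theta_2,\ldots$ of $V$, each refining the previous one and with mesh tending to $0$, such that no cell contains two adjacent vertices and each graph $\Theta_n$ is connected and acyclic.
\end{enumerate}
\end{defn}

By Lemma~\ref{lem:rayless} and repeated use of Lemma~\ref{lem:cells}, every truncation of a dendroid is a combinatorial dendroid.

Fix a combinatorial dendroid $V$ and partitions $\Theta_n$ as above.  Let $\varphi_n(v)$ denote the cell of $\Theta_n$ which contains $v$, so that $\varphi_n(C)$ is the set of cells which meet $C \subseteq V$.  For $m \leq n$, let $\varphi_m^n \colon \Theta_n \to \Theta_m$ send each cell to the cell which contains it.  Both $\varphi_n$ and $\varphi_m^n$ preserve adjacency.

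\begin{lem}
\label{lem:components}
Let $C \subseteq V$ be convex, let $U \subseteq V$ be closed, and let $K$ be the convex component of $U$ containing a given vertex $q \in U$.  Then:
\begin{enumerate}[label=(\arabic{*})]
\item \label{edges} $\varphi_n(C)$ is convex, and any two adjacent cells in $\varphi_n(C)$ contain adjacent vertices of $C$;
\item \label{closed} $K$ is closed; and
\item \label{near} if $\Lambda_n$ denotes the convex component of $\varphi_n(U)$ containing $\varphi_n(q)$, then for each $m$ we have $\varphi_m^n(\Lambda_n) \subseteq \varphi_m(K)$ for all sufficiently large $n$.
\end{enumerate}
\end{lem}

\begin{proof}
For \ref{edges}, the images of the edges in $C$ form a connected graph on the vertex set $\varphi_n(C)$.  As $\Theta_n$ is acyclic, this graph contains the path in $\Theta_n$ between any two cells of $\varphi_n(C)$.  Both assertions follow.

Let $K_n = \{v \in U: \varphi_n(v) \in \Lambda_n\}$.  These sets are closed, they decrease with $n$, and they contain $K$.  Suppose that $v$ belongs to all of them.  For large $n$, the function $\varphi_n$ is one-to-one on the path from $q$ to $v$, so it carries this path onto the path from $\varphi_n(q)$ to $\varphi_n(v)$, which lies in $\varphi_n(U)$.  Hence each vertex on the path from $q$ to $v$ lies in cells of arbitrarily small diameter which meet $U$.  Since $U$ is closed, the path lies in $U$, and $v \in K$.  Thus $K = \bigcap_n K_n$, which proves \ref{closed}.

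For \ref{near}, the union of the cells in $\varphi_m(K)$ is an open set containing $K$, so it contains $K_n$ for all large $n$.  It remains to note that each cell in $\Lambda_n$ meets $K_n$.
\end{proof}

Now fix also a finite family of closed subsets of $V$, which we call \emph{marks}.

\begin{defn}
\label{defn:folding}
A \emph{folding} of a set $C \subseteq V$ is a function $s \colon C \to V$ which sends adjacent vertices to adjacent vertices, and satisfies $s(C \cap M) \subseteq M$ for each mark $M$.

A \emph{folding} of a set of cells $\Gamma \subseteq \Theta_n$ is a function $\theta \colon \Gamma \to V$ which sends adjacent cells to adjacent vertices, and satisfies $\theta(c) \in M$ whenever $c \in \Gamma$ meets a mark $M$.
\end{defn}

We emphasize that a folding of $C$ need not be continuous, and that its values need not lie in $C$.  If $\theta$ is a folding of $\Gamma \subseteq \Theta_m$, then $\theta \circ \varphi_m$ is a locally constant folding of the open set $\bigcup \Gamma$, and $\theta \circ \varphi_m^n$ is a folding of $(\varphi_m^n)^{-1}(\Gamma)$ for each $n \geq m$.  Conversely, we have the following.

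\begin{lem}
\label{lem:extend}
Let $r$ be a locally constant folding of a closed convex set $C$.  Then for some $n$ there is a folding $\theta$ of $\varphi_n(C)$ such that $r = \theta \circ \varphi_n$ on $C$.  In particular, $r$ extends to a locally constant folding of an open set containing $C$.
\end{lem}

\begin{proof}
For each mark $M$, the set $\{v \in C: r(v) \notin M\}$ is closed and disjoint from $M$.  Choose $n$ so large that, for each $M$, no cell of $\Theta_n$ meets both of these sets, and so large that $r$ is constant on $c \cap C$ for each $c \in \varphi_n(C)$.  Let $\theta(c)$ be this constant value.  Then $\theta$ respects the marks by the choice of $n$, and it preserves adjacency by Lemma~\ref{lem:components}\ref{edges}.
\end{proof}

\section{Stabilization of foldings}
\label{sec:stable}

The identity is a folding of $V$, and our goal is to replace it with a locally constant one.  For the induction to work, we must treat arbitrary foldings in place of the identity, and we must be able to keep the value at one chosen vertex.

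\begin{defn}
\label{defn:stable}
Let $s$ be a folding of a closed convex set $C$.  A vertex $p \in C$ is \emph{$s$-stable in $C$} if there is a locally constant folding $r$ of $C$ with $r(p) = s(p)$.  The set $C$ is \emph{$s$-stable} if all of its vertices are $s$-stable in $C$.
\end{defn}

We use the same terms for closed convex subsets $C' \subseteq C$, with $s$ restricted to $C'$.  Clearly, a vertex of $C'$ which is $s$-stable in $C$ is also $s$-stable in $C'$.

\begin{lem}
\label{lem:reduction}
Let $s$ be a folding of a closed convex set $C$.  If every closed convex proper subset of $C$ is $s$-stable, then $C$ is $s$-stable.
\end{lem}

\begin{proof}
Let $p \in C$.  For $R \geq 0$, let $B_R$ be the set of vertices of $C$ which are joined to $p$ by a path of length at most $R$.  These sets cover $C$, and they are closed because $C$ is compact and adjacency is closed.  By the Baire Category Theorem, there exist $R$, $n_0$, and a cell $c_0 \in \varphi_{n_0}(C)$ such that $C \cap c_0 \subseteq B_R$.  Let $U = C \smallsetminus c_0$.  By Lemma~\ref{lem:components}\ref{closed}, the convex components of $U$ are closed convex proper subsets of $C$, so they are $s$-stable.

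For each $n$, regard $\varphi_n(p)$ as the root of the finite connected acyclic graph $\varphi_n(C)$.  The \emph{depth} of a cell $c \in \varphi_n(C)$ is the length of the path from the root to $c$.  Let $\Gamma_n(c) \subseteq \varphi_n(C)$ consist of $c$ and all of its descendants.  Since $\varphi_n$ preserves adjacency, we have:
\begin{enumerate}[label=($\ast$)]
\item \label{shallow} Every cell in $\varphi_n(C)$ which meets $C \cap c_0$ has depth at most $R$.
\end{enumerate}

\begin{claim}
\label{claim:depth}
For each $t \in \{0,\ldots,R+1\}$ and each $q \in C$, there is an integer $m = m(q,t)$ with the following property.  If $n \geq m$, and $c \in \varphi_n(C)$ has depth $t$ and is contained in $\varphi_m(q)$, then there is a folding of $\Gamma_n(c)$ which sends $c$ to $s(q)$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:depth}]
\renewcommand{\qedsymbol}{$\square$ (Claim~\ref{claim:depth})}
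We use downward induction on $t$, beginning with $t = R+1$.  If $q \in c_0$, take $m = n_0$.  By \ref{shallow}, there is then no cell $c$ to consider.

Suppose that $q \in U$, and let $K$ be the convex component of $U$ containing $q$.  Since $K$ is $s$-stable, Lemma~\ref{lem:extend} gives an integer $\ell$ and a folding $\theta$ of $\varphi_\ell(K)$ with $\theta(\varphi_\ell(q)) = s(q)$.  By Lemma~\ref{lem:components}\ref{near}, we can choose $m \geq \ell$ such that $\varphi_\ell^m(\Lambda_m) \subseteq \varphi_\ell(K)$, where $\Lambda_m$ is the convex component of $\varphi_m(U)$ containing $\varphi_m(q)$.  Let $n$ and $c$ be as in the Claim.  All cells in $\Gamma_n(c)$ have depth greater than $R$, so by \ref{shallow} they all meet $U$.  Hence $\varphi_m^n(\Gamma_n(c))$ is a convex subset of $\varphi_m(U)$.  It contains $\varphi_m(q)$, so it lies in $\Lambda_m$.  Therefore $\theta \circ \varphi_\ell^n$ is defined on $\Gamma_n(c)$, and it is the required folding.

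\medskip
Now let $t \leq R$, suppose the Claim holds for $t+1$, and let $q \in C$.  The set of neighbors of $q$ in $C$ is compact.  So we can choose finitely many of them, $q_1,\ldots,q_j$, such that all of them lie in the open set
\[ G = \varphi_{m_1}(q_1) \cup \cdots \cup \varphi_{m_j}(q_j), \quad \textrm{where } m_i = m(q_i,t+1) .\]
The set of vertices which have a neighbor in $C \smallsetminus G$ is closed, and does not contain $q$.  Choose $m$, at least as large as every $m_i$, such that the cell $\varphi_m(q)$ is disjoint from this set, and is also disjoint from each mark which does not contain $q$.

Let $n$ and $c$ be as in the Claim, and let $c'$ be a child of $c$.  By Lemma~\ref{lem:components}\ref{edges}, some vertex of $c' \cap C$ is adjacent to a vertex of $c$.  By the choice of $m$, that vertex of $c' \cap C$ belongs to $G$.  Hence $c' \subseteq \varphi_{m_i}(q_i)$ for some $i$.  As $c'$ has depth $t+1$, there is a folding of $\Gamma_n(c')$ which sends $c'$ to $s(q_i)$, and this vertex is adjacent to $s(q)$.  Take the union of these foldings over all children $c'$, and send $c$ to $s(q)$.  The result preserves adjacency.  If $c$ meets a mark $M$, then $q \in M$ by the choice of $m$, and so $s(q) \in M$.  Thus we have a folding of $\Gamma_n(c)$, as required.
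\end{proof}

Apply Claim~\ref{claim:depth} with $t = 0$, $q = p$, $n = m(p,0)$, and $c = \varphi_n(p)$.  We obtain a folding $\theta$ of $\varphi_n(C)$ which sends $\varphi_n(p)$ to $s(p)$.  The folding $\theta \circ \varphi_n$ shows that $p$ is $s$-stable in $C$.
\end{proof}

Lemma~\ref{lem:reduction} says that there is no minimal unstable set.  This does not yet rule out unstable sets, because a chain of them might have a stable intersection, with the unstable vertices changing along the chain.  We handle this possibility by modifying $s$, so as to confine the unstable vertices to a smaller branch.  It is here that we use the absence of rays.

\begin{thm}
\label{thm:folding}
Let $V$ be a combinatorial dendroid with finitely many marks.  Then there is a locally constant folding $r$ of $V$ such that $r \circ r = r$.
\end{thm}

\begin{proof}
Choose a root $o \in V$.  For $a \in V$, let $Z_a$ be the set of vertices $v$ such that $a$ lies on the path from $o$ to $v$.  Thus $Z_o = V$.  If $a \neq o$, then the only edge between $Z_a$ and its complement is the one which joins $a$ to its parent.  The sets $Z_a$ need not be closed.

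\begin{claim}
\label{claim:branch}
Let $a \in V$, and let $s$ be any folding of any closed convex set $C$.  If every vertex of $C \smallsetminus Z_a$ is $s$-stable in $C$, then $C$ is $s$-stable.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:branch}]
\renewcommand{\qedsymbol}{$\square$ (Claim~\ref{claim:branch})}
Suppose the Claim fails for some $a$.  Since $V$ contains no ray, we can choose such a vertex $a$ so that the Claim holds for every vertex of $Z_a \smallsetminus \{a\}$.  Let $C$ and $s$ be a counterexample for $a$.

Let $\mathcal{C}$ be a maximal chain, under inclusion, of closed convex subsets of $C$ which are not $s$-stable.  Then $L = \bigcap \mathcal{C}$ is non-empty, closed and convex.  If $L$ were not $s$-stable, then Lemma~\ref{lem:reduction} would give a proper subset of $L$ which could be added to $\mathcal{C}$.  So $L$ is $s$-stable.  We note two properties of $\mathcal{C}$:
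\begin{enumerate}[label=(\alph{*})]
\item \label{chain1} every open set which contains $L$ contains a member of $\mathcal{C}$, by compactness; and
\item \label{chain2} each $C' \in \mathcal{C}$ has a vertex which is not $s$-stable in $C'$, and every such vertex lies in $Z_a$, by the hypothesis on $C$.
\end{enumerate}

First we show that $L$ meets $Z_a$.  If not, then by \ref{chain1} some $C' \in \mathcal{C}$ omits $a$.  This set is convex and contains the vertices of $L$, which are outside $Z_a$.  So $C'$ is disjoint from $Z_a$, contrary to \ref{chain2}.

Let $e$ be a vertex of $L \cap Z_a$ at the least graph distance from $o$.  Then either $e = a$, or the parent of $e$ does not belong to $L$.  Since $L$ is $s$-stable, Lemma~\ref{lem:extend} gives an open set $G \supseteq L$ and a locally constant folding $r$ of $G$ with $r(e) = s(e)$.  By \ref{chain1}, choose $C' \in \mathcal{C}$ which is contained in $G$ and which, if $e \neq a$, omits the parent of $e$.  In both cases we have
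\[ C' \cap Z_a \subseteq Z_e .\]
By \ref{chain2}, there is a vertex $p \in C' \cap Z_e$ which is not $s$-stable in $C'$.  The folding $r$ shows that $p \neq e$.  So $p \in Z_b$ for some child $b$ of $e$.  Define $s' \colon C' \to V$ by
\[ s'(v) = \begin{cases}
s(v) & \textrm{if } v \in Z_b, \\
r(v) & \textrm{if } v \notin Z_b.
\end{cases} \]
The only edge between the two parts of $C'$ joins $e$ to $b$, and $s'(e) = r(e) = s(e)$ is adjacent to $s(b) = s'(b)$.  Both $s$ and $r$ respect the marks.  Hence $s'$ is a folding of $C'$.

Every vertex of $C' \smallsetminus Z_b$ is $s'$-stable in $C'$, as witnessed by $r$.  Since $b \in Z_a \smallsetminus \{a\}$, the Claim holds for $b$, and so $C'$ is $s'$-stable.  In particular, some locally constant folding of $C'$ sends $p$ to $s'(p) = s(p)$.  This contradicts the choice of $p$.
\end{proof}

Apply Claim~\ref{claim:branch} with $a = o$, $C = V$, and $s$ the identity.  The hypothesis is vacuous, so there is a locally constant folding $r_0$ of $V$.  All iterates of $r_0$ are locally constant foldings.  Since $r_0(V)$ is finite, these iterates form a finite semigroup, and so one of them is idempotent.
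\end{proof}

\section{Approximation by retractions}
\label{sec:approx}

A folding will give us a map of the dendroid into one of its subtrees, which has the desired properties up to motion along small arcs.  In this section we show how to make these properties exact.  Recall that $D(x,y) = \diam\,[x,y]$.

\begin{lem}
\label{lem:correct}
Let $X$ be a dendroid, let $Y_1,\ldots,Y_k$ be subcontinua of $X$, and let $T \subseteq X$ be a tree which meets $Y_i \cap Y_j$ whenever this set is non-empty, including when $i = j$.  Let $\delta > 0$, and let $h \colon X \to T$ be a map such that:
\begin{enumerate}[label=(\arabic{*})]
\item \label{corr1} $D(h(x),x) < \delta$ for each $x \in T$; and
\item \label{corr2} for each $j$ and each $x \in Y_j$, there exists $y \in T \cap Y_j$ with $D(h(x),y) < \delta$.
\end{enumerate}
Then there is a retraction $\rho \colon X \to T$ such that $\rho(Y_j) \subseteq Y_j$ for each $j$, and $D(\rho(x),h(x)) < 2^{k+1} \delta$ for all $x \in X$.
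\end{lem}

\begin{proof}
Measure the lengths of arcs in $T$ by identifying each edge of $T$ with a unit interval.  The point of an arc $[y,z] \subseteq T$ at a given length from $z$ depends continuously on $y$, $z$, and that length.  We will construct retractions $h_0,\ldots,h_k$ of $X$ onto $T$ such that
\[ h_j(Y_i) \subseteq Y_i \textrm{ for } i \leq j, \quad \textrm{and} \quad D(h_j(x),h(x)) < (2^{j+1}-1) \delta \textrm{ for all } x \in X .\]
Then $\rho = h_k$ is as required.

Let $g \colon X \to T$ be any retraction.  By \ref{corr1}, the open set $\{x: D(h(x),g(x)) < \delta\}$ contains $T$.  Choose a map $\lambda \colon X \to [0,1]$ which equals $1$ on $T$ and $0$ outside this open set.  Let $h_0(x)$ be the point of $[h(x),g(x)]$ which lies the fraction $\lambda(x)$ of the way from $h(x)$ to $g(x)$.

Suppose that $h_{j-1}$ has been defined.  For each $i$, let $T_i$ denote the tree $T \cap Y_i$.  Let $z(x)$ be the first point of $T_j$ from $h_{j-1}(x)$, and let $\ell(x)$ be the length of the arc $A_x = [h_{j-1}(x),z(x)]$.  Both $z$ and $\ell$ are continuous.  By \ref{corr2} and the triangle inequality, $\diam(A_x) < 2^j \delta$ for each $x \in Y_j$.  Choose an open set $O \supseteq Y_j$ on which this inequality still holds, and which misses every $Y_i$ that is disjoint from $Y_j$.

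The closed sets $Y_j$ and $T \cup (X \smallsetminus O)$ intersect in $T_j$, and $\ell$ vanishes there.  So by the Tietze Extension Theorem there is a map $\psi \colon X \to [0,\infty)$ which equals $0$ on $Y_j$ and equals $\ell$ on $T \cup (X \smallsetminus O)$.  Let $h_j(x)$ be the point of $A_x$ at length $\min\{\psi(x),\ell(x)\}$ from $z(x)$.  Then $h_j$ agrees with $h_{j-1}$ on $T \cup (X \smallsetminus O)$, so it is a retraction.  Also $h_j(Y_j) \subseteq T_j$, and $D(h_j(x),h_{j-1}(x)) < 2^j \delta$ for all $x$, which gives the required estimate.

Finally, let $i < j$ and $x \in Y_i$.  If $Y_i \cap Y_j = \emptyset$, then $h_j(x) = h_{j-1}(x) \in T_i$.  Otherwise $T_i$ meets $T_j$.  Since $h_{j-1}(x) \in T_i$, it follows that $A_x \subseteq T_i$, and again $h_j(x) \in T_i$.
\end{proof}

\section{Proof of the Main Theorem}
\label{sec:main proof}

Let $X$, $T_0$, $Y_1,\ldots,Y_k$ and $\varepsilon$ be as in Theorem~\ref{thm:main}.  By enlarging $T_0$, we may assume that it meets each non-empty set $Y_i \cap Y_j$, including those with $i = j$.  Choose $\eta > 0$ with $(2^{k+2}+3)\eta < \varepsilon$, and an admissible cover $\mathcal{F} = \langle F_1,\ldots,F_m \rangle$ by sets of diameter less than $\eta$.  Let $V = \trunc{X}{\mathcal{F}}$.  By Lemma~\ref{lem:rayless}, there is a finite set $S \subseteq V$ with $T_0 \subseteq |S|$.  We take the following sets as marks:
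\begin{itemize}
\item the sets $V_1,\ldots,V_m$;
\item the singletons $\{v\}$, for $v \in S$; and
\item the sets $M_j = \{v \in V: |v| \cap Y_j \neq \emptyset\}$, for $j = 1,\ldots,k$.
\end{itemize}
Each $M_j$ is closed, being the union of the images of the compact sets $F_i \cap Y_j$ in the spaces $V_i$.

Let $r$ be the folding given by Theorem~\ref{thm:folding}, and let $W = r(V)$.  Then $W$ is a finite convex set which contains $S$, and $r$ is the identity on $W$.  For each $w \in W$, choose a point $a_w \in |w|$, and for each $j$ with $w \in M_j$ choose a point $a_{w,j} \in |w| \cap Y_j$.  Let $T$ be the smallest tree which contains $T_0$ and all of these points.  Since $|W|$ is a continuum which contains $T_0$ and these points, we have $T \subseteq |W|$.

\begin{claim}
\label{claim:map}
There is a map $h \colon X \to T$ such that for every $v \in V$,
\[ D(h(x),y) < 2\eta \quad \textrm{for all } x \in |v| \textrm{ and } y \in |r(v)| .\]
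\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:map}]
\renewcommand{\qedsymbol}{$\square$ (Claim~\ref{claim:map})}
Choose $n$ such that $r$ is constant on each cell $c \in \Theta_n$, and denote its value there by $r(c)$.  The closed sets $|c|$ cover $X$, and two of them meet only if the cells are equal or adjacent.  Choose open sets $G_c \supseteq |c|$ which have this same property.  As $\Theta_n$ is acyclic, no point lies in three of the sets $G_c$.  So a partition of unity subordinate to this cover gives a map $\kappa$ from $X$ to the geometric realization of $\Theta_n$, such that for each $x \in G_c$, the point $\kappa(x)$ either is $c$ or lies on a closed edge containing $c$.

Map the geometric realization into $T$ by sending each vertex $c$ to $a_{r(c)}$, and each edge $cc'$ into the arc $[a_{r(c)},a_{r(c')}]$.  Let $h$ be the composition of $\kappa$ with this map.  If $c$ and $c'$ are adjacent, then so are $r(c)$ and $r(c')$.  In this case $|r(c)| \cup |r(c')|$ is a continuum of diameter less than $2\eta$, and it contains the image of the edge $cc'$.  Taking $c = \varphi_n(v)$, we see that for each $x \in |v|$ some continuum of diameter less than $2\eta$ contains both $h(x)$ and $|r(v)|$.  The Claim follows.
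\end{proof}

We draw three conclusions from Claim~\ref{claim:map}.
\begin{enumerate}[label=(\alph{*})]
\item \label{concl1} Let $x \in X$, and choose $v$ with $x \in |v|$.  Since the sets $V_i$ are marks, $|v|$ and $|r(v)|$ lie in the same set $F_i$.  Hence $d(x,h(x)) < 3\eta$.
\item \label{concl2} Let $x \in T$.  Then $x \in |w|$ for some $w \in W$, and $r(w) = w$.  Hence $D(h(x),x) < 2\eta$.
\item \label{concl3} Let $x \in Y_j$, and choose $v$ with $x \in |v|$.  Then $v \in M_j$, so $w = r(v) \in M_j$.  Hence $D(h(x),a_{w,j}) < 2\eta$, where $a_{w,j} \in T \cap Y_j$.
\end{enumerate}

By \ref{concl2} and \ref{concl3}, Lemma~\ref{lem:correct} applies with $\delta = 2\eta$.  It gives a retraction $\rho \colon X \to T$ with $\rho(Y_j) \subseteq Y_j$ for each $j$.  By \ref{concl1}, for every $x \in X$ we have
\[ d(x,\rho(x)) \leq d(x,h(x)) + D(h(x),\rho(x)) < 3\eta + 2^{k+2}\eta < \varepsilon .\]
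Theorem~\ref{thm:main} is proved. \qed

\section{Discussion and questions}
\label{sec:discussion}

Since the tree $T_0$ in Theorem~\ref{thm:main} can be prescribed, the retractions can be arranged into an inverse system.  The convergence argument below is of the kind used by Brown \cite{brown1960} and Mioduszewski \cite{mioduszewski1963}.

\begin{cor}
\label{cor:inverse limit}
Let $X$ be a dendroid, and let $Y_1,Y_2,\ldots$ be subcontinua of $X$.  There exist trees $T_1 \subseteq T_2 \subseteq \cdots$ in $X$, and retractions $\pi_n \colon X \to T_n$ converging uniformly to the identity, such that $\pi_n = \pi_n \circ \pi_{n+1}$ for all $n$, and $\pi_n(Y_j) \subseteq Y_j$ for all $j \leq n$.  Consequently, $X$ is homeomorphic to $\varprojlim \langle T_n, \pi_n {\restriction}_{T_{n+1}} \rangle$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}, we can recursively choose trees $T_n \supseteq T_{n-1}$ and $\varepsilon_n$-retractions $\rho_n \colon X \to T_n$ which map each of $Y_1,\ldots,Y_n$ into itself.  Here we take $\varepsilon_n \leq 2^{-n}$ so small that, for each $i < n$, the map $\rho_i \circ \cdots \circ \rho_{n-1}$ sends points at distance less than $\varepsilon_n$ to points at distance less than $2^{-n}$.

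For each $i$, the maps $\rho_i \circ \cdots \circ \rho_n$ then converge uniformly, as $n \to \infty$, to a map $\pi_i \colon X \to T_i$ which moves points by at most $2^{1-i}$.  This map is the identity on $T_i$, it sends each of $Y_1,\ldots,Y_i$ into itself, and $\pi_i = \rho_i \circ \pi_{i+1}$.  The last equation shows that $\pi_i = \rho_i$ on $T_{i+1}$, so $\pi_i = \pi_i \circ \pi_{i+1}$.  The map $x \mapsto \langle \pi_n(x) \rangle_{n \geq 1}$ into the inverse limit is one-to-one because $\pi_n(x) \to x$.  Its image is compact, and is dense because each $\pi_n$ is onto.  So it is a homeomorphism.
\end{proof}

For a continuum $X$, let $2^X$ and $C(X)$ denote the spaces of non-empty closed subsets and of subcontinua of $X$, respectively, with the Hausdorff metric.

\begin{cor}
\label{cor:fpp}
Let $Z$ be a finite or countable product in which each factor is a dendroid, the cone over a dendroid, or a hyperspace $2^X$ or $C(X)$ of a dendroid $X$.  Then $Z$ has the fixed-point property.
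\end{cor}

\begin{proof}
A retraction of $X$ onto a tree $T$ induces retractions of the cone over $X$, of $2^X$, and of $C(X)$ onto the corresponding spaces for $T$.  These are uniformly close to the identity when the original retraction is sufficiently close to the identity.  The cone over $T$ is a contractible polyhedron, hence an absolute retract, and $2^T$ and $C(T)$ are absolute retracts by Wojdys{\l}awski's theorem that this holds for every locally connected continuum \cite{wojdyslawski1939}.  Taking products, Theorem~\ref{thm:main} gives, for each $\varepsilon > 0$, an $\varepsilon$-retraction $\rho$ of $Z$ onto a compact absolute retract $A$.

Let $f \colon Z \to Z$ be a map.  Then $\rho \circ f {\restriction}_A$ has a fixed point $z$, and $d(z,f(z)) < \varepsilon$.  Since $\varepsilon$ is arbitrary and $Z$ is compact, $f$ has a fixed point.
\end{proof}

\medskip

Theorem~\ref{thm:main} does not extend to all uniquely arcwise connected continua, since the Warsaw circle is not tree-like.  That example contains a subcontinuum which is not arcwise connected.  If we exclude such subcontinua but allow simple closed curves, then the truncation is still a connected compact graph.  It may have cycles, however, and both of the inductions in Section~\ref{sec:stable} rely on their absence.

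\begin{question}
Let $X$ be a continuum all of whose subcontinua are arcwise connected.  Does $X$ admit, for every $\varepsilon > 0$, an $\varepsilon$-retraction onto a subcontinuum homeomorphic to a finite graph?
\end{question}

\end{document}
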